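\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bR}{\mathbf R}
\newcommand{\bT}{\mathbf T}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\End}{End}
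\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}
\title{Translates of adelic periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the adelic form of the theorem of Eskin, Mozes and Shah. If $\bH$ is a connected $\Q$-subgroup without rational characters of a linear algebraic group $\bG$, then every limit of translates of the periodic orbit of $\bH(\A)$ by elements of $\bG(\A)$ is either zero or a homogeneous probability measure. The translating elements may involve unboundedly many primes, and $\bH$ may be a torus of any rank. As an application we decide when packets of compact diagonal orbits coming from a fixed number field of arbitrary degree equidistribute.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Context}
Algebraic groups in this paper are linear. Groups, subgroups and representations are defined over $\Q$ unless we say otherwise. Put $[\bG]=\bG(\Q)\backslash\bG(\A)$, and write $\mu g$ for the right translate of a measure $\mu$ on $[\bG]$ by $g\in\bG(\A)$. A probability measure is \emph{homogeneous} if it is concentrated on one orbit of its stabilizer. A connected group $\bH$ \emph{without characters}, meaning without nontrivial $\Q$-characters, has an invariant probability measure $\mu_\bH$ on $[\bH]$.

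\begin{problem}\label{prob}
Given $\bH\subset\bG$ and $g_i\in\bG(\A)$, describe the weak$^*$ limits of $\mu_\bH g_i$.
\end{problem}

\noindent The closest earlier work falls into three groups.
\begin{itemize}
\item \emph{Finitely many places.} Eskin, Mozes and Shah \cite{EMS96,EMS97} treated real translates. Shapira and Zheng \cite[Theorem 1.7]{SZ} allowed $g_i\in\bG(\Q_S)$, for a fixed finite set $S$, when $\bG$ and $\bH$ are reductive and $\bH$ contains a maximal torus of $\bG$. Richard and Zamojski \cite{RZ} treated general reductive $\bH$ in a semisimple $\bG$, again for fixed $S$, under a stability hypothesis on $g_i$.
\item \emph{Semisimple $\bH$.} Here unipotent flows act from the start, and adelic results are known. See Gorodnik and Oh \cite{GO} and, for effective statements, \cite{EMMV}.
\item \emph{Tori in particular groups.} Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV} treated maximal tori in $\PGL_2$ and $\PGL_3$, and in $\PGL_d$ for prime $d$ assuming subconvexity. The preprints \cite{OA1,OA2} treat totally real packets in prime degree and in primitive quartic fields unconditionally. Khayutin \cite{Kh} studied diagonal tori in products of forms of $\PGL_2$.
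\end{itemize}
The difficulty in Problem~\ref{prob} arises when $\bH$ is a torus and $g_i$ tends to infinity while staying bounded at each place. Then no unipotent invariance is visible in the limit. We solve the problem with no restriction on $\bG$, $\bH$ or $g_i$.

\subsection{Motivating example}
Let $X=\PGL_d(\Z)\backslash\PGL_d(\R)$. Let $K\subset\overline\Q$ be totally real of degree $d\ge2$, with real embeddings $\sigma_k$, and let $\mathfrak a\subset K$ be a lattice with basis $\alpha_1,\dots,\alpha_d$. In this basis, multiplication by $K^\times$ defines a maximal torus $\bT\subset\PGL_d$. Put $g_{\mathfrak a}=(\sigma_k(\alpha_j))_{j,k}\in\PGL_d(\R)$, and let $\nu_{\mathfrak a}$ be the projection of $\mu_\bT g_{\mathfrak a}$ to $X$. This is the uniform measure on the \emph{packet} of $\mathfrak a$: the union of the compact diagonal orbits attached to the lattices that are everywhere locally homothetic to $\mathfrak a$.

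Call a set $\cP$ of primes \emph{$(\delta,x_0)$-dense} if $\#(\cP\cap[1,x])\ge x^\delta$ for all $x\ge x_0$. We always take $0<\delta\le1$.

\begin{theorem}\label{packets}
Let $K_i$ be totally real fields of degree $d$ whose sets of completely split primes are $(\delta,x_0)$-dense, with $\delta,x_0$ independent of $i$. (This holds if $K_i$ is constant.) Let $\mathfrak a_i\subset K_i$ be lattices with multiplier rings $\mathcal O_i$. If no irrational number lies in infinitely many $\mathcal O_i$, then $\nu_{\mathfrak a_i}s_i$ converges to the Haar probability measure on $X$ for all $s_i\in\PGL_d(\R)$.
\end{theorem}

The degree is arbitrary, and the fields may have subfields. For $s_i=e$ the condition on $\mathcal O_i$ is also necessary, because the lattices preserved by a given nonscalar matrix form a closed null set.

\subsection{Limiting distributions of adelic periodic orbits}
For connected $\bG$, write $\bG=\bM\ltimes\bR$ with $\bR$ the unipotent radical, and let $\bZ$ be the connected centre of $\bM$. The subgroup $\bG^u=[\bM,\bM]\ltimes\bR$ is generated by the unipotent elements. We call it simply connected if $[\bM,\bM]$ is. There is a central isogeny $\widetilde\bG=(\bZ\times[\bM,\bM]^{\rm sc})\ltimes\bR\to\bG$, and $\bG(\A)^+$ denotes the image of $\widetilde\bG^u(\A)$. If $M$ is a closed subgroup with $\bG(\Q)\bG(\A)^+\subset M\subset\bG(\A)$, and $\bG$ is without characters, then $\mu_M$ denotes the invariant probability measure on $\bG(\Q)\backslash M$.

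\begin{theorem}\label{main}
Let $\bH$ be a connected subgroup without characters of an algebraic group $\bG$, and let $g_i\in\bG(\A)$. After passing to a subsequence, one of the following holds.
\begin{enumerate}
\item $\mu_\bH g_i\to0$.
\item There are a connected subgroup $\bL\subset\bG$ without characters, a closed subgroup $M$ with $\bL(\Q)\bL(\A)^+\subset M\subset\bL(\A)$, and elements $\gamma_i\in\bG(\Q)$, $h_i\in\bH(\A)$, $k\in\bG(\A)$ such that
\[
\gamma_i^{-1}\bH\gamma_i\subset\bL,\qquad\gamma_i^{-1}h_ig_i\to k,\qquad\mu_\bH g_i\to\mu_Mk.
\]
\end{enumerate}
If $\bG$ is connected, reductive and without characters, and $\bH$ lies in no proper parabolic $\Q$-subgroup, then \textup{(1)} does not occur.

More generally, let $\mu_H$ be the normalized restriction of $\mu_\bH$ to the orbit of an open subgroup $H\subset\bH(\A)$. Then every limit of $\mu_Hg_i$ is zero or a homogeneous probability measure, and zero is excluded under the same hypothesis.
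\end{theorem}

The measures in \cite[Theorem 1.7]{SZ} are the projections of $\mu_Hg_i$ with $g_i\in\bG(\Q_S)$ and $H$ compact away from $S$. For the groups considered there, the answer is explicit.

\begin{corollary}\label{maxrank}
Let $\bH\subset\bG$ be connected reductive groups without characters, with $\bH$ containing a maximal torus of $\bG$. Then every limit of $\mu_\bH g_i$ is a homogeneous probability measure. If $g_i\to\infty$ in $\bL(\A)\backslash\bG(\A)$ for each of the finitely many connected $\bL$ with $\bH\subset\bL\subsetneq\bG$, then every limit is $\bG(\A)^+$-invariant.
\end{corollary}

We deduce these results from a theorem in which the acting group may vary. Let $\cP(\bH)$ be the set of primes $\ell$ such that a Levi subgroup of $\bH$ splits over $\Q_\ell$. Consider homomorphisms $\varphi_i:\bH_i\to\bG$ of connected groups without characters. The sequence is \emph{generic} if no proper subgroup of $\bG$ contains infinitely many of the images. It is \emph{tame} if the following two conditions hold.
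\begin{enumerate}
\item[(T1)] The sets $\cP(\bH_i)$ are $(\delta,x_0)$-dense, with $\delta,x_0$ independent of $i$.
\item[(T2)] The connected centre of a Levi subgroup of $\bH_i$ is generated by $\overline\Q$-cocharacters $\lambda$ for which the weights of $\varphi_i\lambda$ on a fixed faithful representation of $\bG$ are bounded independently of $i$.
\end{enumerate}
Condition (T2) says that the $\varphi_i\lambda$ lie in finitely many $\bG(\overline\Q)$-conjugacy classes. Their weights are therefore bounded on each representation. By Chebotarev's theorem, a sequence of conjugates of one homomorphism is tame.

\begin{theorem}\label{generic}
Let $\varphi_i:\bH_i\to\bG$ be tame and generic. Then every limit of $\mu_i=\varphi_{i*}\mu_{\bH_i}$ is a probability measure $\mu_M$ with $\bG(\Q)\bG(\A)^+\subset M$.
\end{theorem}

\begin{remark}
We obtain no rate of convergence. We also do not remove (T1) for varying tori; doing so would settle the higher-dimensional Duke problem in all degrees. Averaging over the adelic orbit is essential. Single real orbits can lose mass, as in the example of Ubis \cite{AS} recalled in \cite{SZ}, and as in \cite{SY}.
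\end{remark}

\subsection{About the proof of Theorem~\ref{generic}}
The main new ingredient is a nondivergence theorem that is uniform over all adelic norms (\S\ref{nondiv}). It says that, for most points of $[\bH]$, a large gap in the successive minima comes from an $\bH$-invariant subspace. For a torus we show that such a subspace is usually invariant modulo most small split primes. This produces an exponentially larger gap in another representation, and we iterate. At a single prime we use the method of Kleinbock and Margulis \cite{KM,KT}, in a form similar to that of de Saxc\'e \cite{Sa}.

Applied to distorted norms, the same theorem shows that limit measures have a Diophantine property (\S\ref{dioph}). This replaces linearization. In \S\ref{rigid} we classify Diophantine measures that are invariant under tori at many primes. The idea that many primes force positive entropy is due to Bourgain and Lindenstrauss \cite{BL,Li}. Turning relative entropy into unipotent invariance goes back to Rudolph \cite{Ru}. Einsiedler and Lindenstrauss \cite{EL} combined the two ideas for forms of $\SL_2$, and \S\ref{rigid} adapts their strategy to general groups. The reduction of Theorem~\ref{main} to generic sequences follows \cite{EMS96}.

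\section{Heights and polynomial maps}\label{heights}

Groups act on vectors from the right. A \emph{norm} on a $\Q$-vector space $V$ is a family $(\|\cdot\|_v)_v$, where $\|\cdot\|_\infty$ is Euclidean and $\|\cdot\|_p$ is the gauge of $\Lambda\otimes\Z_p$ for a lattice $\Lambda\subset V$. It induces norms on exterior and tensor powers. For a vector $w\ne0$, and for a subspace $W$ with Pl\"ucker vector $p_W$, put
\[
\hgt(w)=\sum_v\log\|w\|_v,\qquad\hgt(W)=\hgt(p_W)=\log\operatorname{covol}(\Lambda\cap W).
\]
Only finitely many subspaces have height below a given bound. The \emph{translate} of the norm by $g\in\GL(V)(\A)$ is $w\mapsto\|wg_v\|_v$, and its height is denoted by $\hgt_g$. A group $\bH$ without characters fixes $p_W$ whenever it preserves $W$. Hence
\begin{equation}\label{invht}
\hgt_h(W)=\hgt(W)\qquad\text{for $\bH$-invariant $W$ and $h\in\bH(\A)$.}
\end{equation}
Suppose that a norm is increased at a prime $p$, and that its unit ball in $W\otimes\Q_p$ shrinks by the index $I$. Then $\hgt(W)$ increases by $\log I$, and on $W\otimes\Q_p$ the norm increases by a factor at most $I$.

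Let $n=\dim V$, let $m_1\le\dots\le m_n$ be the logarithms of the successive minima of $\Lambda$, and put $\Sigma(k)=m_1+\dots+m_k$. If $m_{k+1}-m_k>\rho$, the vectors of height at most $m_k$ span a $k$-dimensional subspace. We call it a \emph{$\rho$-gap subspace}.

\begin{lemma}\label{gn}
Put $\kappa=2n^3$.
\begin{enumerate}
\item[(a)] Some $k$-dimensional subspace has height at most $\Sigma(k)$, and every nonzero $w\in\bigwedge^kV$ has $\hgt(w)\ge\Sigma(k)-\kappa$. If $W$ is a $\rho$-gap subspace of dimension $k$, then $\hgt(W)\le\Sigma(k)$, and $\hgt(w)>\Sigma(k)+\rho-\kappa$ for $w\notin\Q p_W$.
\item[(b)] Every nonzero element of $V\otimes V$ has height at least $2m_1-\kappa$.
\item[(c)] $\hgt(W\cap W')+\hgt(W+W')\le\hgt(W)+\hgt(W')$.
\item[(d)] For $\alpha\ge m_1$ and $\rho>0$, there is a subspace that contains all vectors of height at most $\alpha$, is spanned by vectors of height at most $\alpha+n\rho$, and is either $V$ or a $\rho$-gap subspace.
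\end{enumerate}
\end{lemma}
\begin{proof}
The upper bounds are Hadamard's inequality. Let $e_1,\dots,e_n\in\Lambda$ realize the minima. By Minkowski's second theorem, they span a sublattice of index at most $n!$, and the dual basis satisfies $\|e_j^*\|_\infty\le n!e^{-m_j}$. Consider an integral exterior form or tensor of degree $k$ with a nonzero coordinate of multi-index $J$. That coordinate has absolute value at least $(n!)^{-k}$, so the length of the element is at least $(n!)^{-2k}\exp(\sum_{j\in J}m_j)$. This gives (a) and (b). Part (c) is the standard submodularity of covolumes. For (d), one of the intervals $(\alpha+j\rho,\alpha+(j+1)\rho]$, $0\le j<n$, contains no minimum.
\end{proof}

Let $\ell$ be a prime, and let $B$ be a ball in $\Q_\ell$ or $B=\Z_\ell^\times$. The \emph{cells} of $B$ are $B$ and the balls contained in it. Each cell is the disjoint union of $\ell$ or $\ell-1$ maximal smaller cells, its \emph{children}.

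\begin{lemma}\label{poly}
Let $P$ be a polynomial of degree at most $e<\ell-1$ with values in $V\otimes\Q_\ell$, and let $B'$ be a cell. Outside at most $e$ children of $B'$ we have $\|P\|_\ell=\sup_{B'}\|P\|_\ell$. This supremum is at most $\ell^e$ times the supremum over any child. For $B'=\Z_\ell^\times$, it is the largest norm of a coefficient of $P$.
\end{lemma}
\begin{proof}
After rescaling, $B'$ is $\Z_\ell$ or $\Z_\ell^\times$, and the largest norm of a coefficient is $1$. The reduction of $P$ modulo $\ell$ has at most $e$ zeros, which gives the first and last assertions. For $a\in\Z_\ell$, some coefficient of $s\mapsto P(a+\ell s)$ has norm at least $\ell^{-e}$, which gives the second.
\end{proof}

The next lemma is a Kleinbock--Margulis estimate. We include the proof because we need its dependence on $\ell$ and $n$.

\begin{lemma}\label{km}
Let $u:B\to\GL(V\otimes\Q_\ell)$ have polynomial entries of degree at most $d$, with $|\det u(t)|_\ell=1$. Let $\rho\ge4n^3+2n^2d\log\ell$. For all $t\in B$ outside a proportion $2n^2d/(\ell-1)$, every $\rho$-gap subspace $W$ of the translate by $u(t)$ satisfies
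\[
\|p_Wu(t)\|_\ell=\sup_{s\in B}\|p_Wu(s)\|_\ell.
\]
\end{lemma}
\begin{proof}
Put $e=nd$, $A=e\log\ell$ and $\eps=e/(\ell-1)$. We may assume $\eps<1$. Write $\hgt_t$ for $\hgt_{u(t)}$. Let $c(k)$ be the minimum of $\sup_B\hgt_t(W)$ over $k$-dimensional $W$, attained at $W_k$. Let $\phi$ be the largest convex minorant of $c$ on $\{0,\dots,n\}$, and put $\psi_W(t)=\hgt_t(W)-\phi(\dim W)$. Then $\psi_0=\psi_V=0$, and $\sup_B\psi_W\ge0$ for every $W$.

For a chain $\cF$ of subspaces containing $0$ and $V$, let $\cC(\cF)$ be the set of subspaces outside $\cF$ that are comparable with all its members. We claim the following. Suppose that $B'$ is a cell with $\sup_{B'}\psi_W\ge0$ for all $W\in\cC(\cF)$. Then for all $t\in B'$ outside a proportion $(n+1-|\cF|)\eps$, there is a chain $\cF'\supset\cF$ with
\[
0\le\psi_W(t)\le A\quad(W\in\cF'\setminus\cF),\qquad\psi_W(t)\ge0\quad(W\in\cC(\cF')).
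\]
We use downward induction on $|\cF|$. If $\psi_W(t)\ge0$ for all $W\in\cC(\cF)$, take $\cF'=\cF$. Otherwise, take the largest cell in $B'$ containing $t$ on which some $\psi_W$, $W\in\cC(\cF)$, is negative throughout. This cell is not $B'$; let $B''$ be its parent. Then $B''$ satisfies the hypothesis of the claim. By Lemma~\ref{poly}, $0\le\psi_W\le A$ on $B''$ outside a proportion $\eps$. The maximal cells among these $B''$ are disjoint. Apply the induction hypothesis on each of them to $\cF\cup\{W\}$. This proves the claim.

Apply the claim to $B$ and $\{0,V\}$, and fix $t$ with a resulting chain $0=F_0\subset\dots\subset F_r=V$. For any subspace $W$, put $W^j=(W\cap F_j)+F_{j-1}$. Lemma~\ref{gn}(c) and the convexity of $\phi$ give
\[
\hgt_t(W)\ge\sum_j\bigl(\hgt_t(W^j)-\hgt_t(F_{j-1})\bigr)\ge\sum_j\bigl(\phi(\dim W^j)-\phi(\dim F_{j-1})-A\bigr)\ge\phi(\dim W)-nA.
\]
Let $\Sigma_t$ be the function $\Sigma$ for the translate by $u(t)$. Then $\Sigma_t\ge\phi-nA$. Also $\Sigma_t-\kappa$ is a convex minorant of $c$, so $\Sigma_t\le\phi+\kappa$.

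Now let $W$ be a $\rho$-gap subspace of dimension $k$ at $t$. Since $\rho\ge2(\kappa+nA)$, the second difference of $\phi$ at $k$ is positive, so $\phi(k)=c(k)$. Hence $\hgt_t(W_k)\le\Sigma_t(k)+nA$, and $W=W_k$ by Lemma~\ref{gn}(a). By Lemma~\ref{poly}, all the $W_k$ satisfy the required equality outside a further proportion $n\eps$.
\end{proof}

\section{Nondivergence}\label{nondiv}

A representation $V$ of a connected group $\bH$ has \emph{complexity at most $D$} if $\dim V\le D$ and the connected centre of a Levi subgroup is generated by cocharacters whose weights on $V$ lie in $[-D,D]$.

\begin{theorem}\label{nd}
Given $D,\delta,x_0$ and $\eps>0$, the following holds for all sufficiently large $\rho$. Let $\bH$ be connected and without characters, with $\cP(\bH)$ $(\delta,x_0)$-dense. Let $V$ be a representation of complexity at most $D$, with an arbitrary norm. Then for all $h\in[\bH]$ outside a set of measure $\eps$, every $\rho$-gap subspace of the translate by $h$ is $\bH$-invariant.
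\end{theorem}

Replacing $h$ by $\gamma h$, with $\gamma\in\bH(\Q)$, replaces a gap subspace $W$ by $W\gamma^{-1}$. So the condition is well defined on $[\bH]$.

\subsection{The case of a torus}
\begin{proposition}\label{torus}
There is $\rho_0=\rho_0(\delta,x_0)$ with the following property. Let $\bT$ be an anisotropic torus with $\cP(\bT)$ $(\delta,x_0)$-dense, and let $\lambda$ be a $\overline\Q$-cocharacter of $\bT$. Let $V$ be a normed representation of dimension at most $D$ on which the weights of $\lambda$ lie in $[-D,D]$, and let $\rho\ge\max(\rho_0,4^{20D})$. Then the set of $\tau\in[\bT]$ for which the translate by $\tau$ has a $\rho$-gap subspace that is not $\lambda$-invariant has measure at most $\rho^{-1/4}$.
\end{proposition}
\begin{proof}
Fix a basis $X_j$ of $\Lie\bT$, and put $\Delta=\max_j\sum_v\log^+\|X_j\|_v$, using operator norms on $V$. Translation by $\tau$ does not change $\Delta$. Since $X_j$ raises heights by at most $\Delta$, every $\rho$-gap subspace is $\bT$-invariant when $\rho\ge\Delta$. We argue by induction on $\lceil\Delta-\rho\rceil$, for all $V$, $D$, $\rho$ and all norms at once.

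Put $D_1=4^D\le\rho^{1/20}$ and $Q=e^{\sqrt\rho}$. All inequalities below hold when $\rho_0$ is large in terms of $\delta$ and $x_0$. Choose a set $\cL$ of $\lceil Q^{\delta/4}\rceil$ primes in $\cP(\bT)\cap(Q^{\delta/2},Q]$, and put $\Theta=\sum_{\ell\in\cL}\log\ell$. For $\ell\in\cL$, an embedding $\overline\Q\to\overline\Q_\ell$ makes $\lambda$ a $\Q_\ell$-cocharacter. Invariance of a rational subspace under $\lambda$ does not depend on this embedding.

Fix $0<k<\dim V$ and put $E=\bigwedge^kV$. The weights on $E$ lie in $[-D^2,D^2]$. Write $w=\sum_mw_m$ for the weight decomposition in $E\otimes\Q_\ell$.

\emph{Step 1: adapting the norm.} Define a norm $\|\cdot\|^\sharp\ge\|\cdot\|$ on $E$ by changing the given one at each $\ell\in\cL$ to
\[
\|w\|^\sharp_\ell=\max_m\|w_m\|_\ell=\sup_{t\in\Z_\ell^\times}\|w\lambda(t)\|_\ell.
\]
Apply Lemma~\ref{km} to $u(t)=t^D\lambda(t)$ on $\Z_\ell^\times$, and use the invariance of $\mu_\bT$ under $\lambda(\Z_\ell^\times)$. We find that, outside a set of $\tau$ of measure
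\begin{equation}\label{err1}
4D^3|\cL|/(Q^{\delta/2}-1),
\end{equation}
every $\rho$-gap subspace $W$ satisfies $\hgt^\sharp_\tau(p_W)=\hgt_\tau(p_W)$.

Let $\Omega\subset[\bT]$ be the set of $\tau$ for which there is a line $\Q w\subset E$ with $\hgt_\tau^\sharp(w')>\hgt^\sharp_\tau(w)+\rho/2$ for all $w'\notin\Q w$. By Lemma~\ref{gn}(a), any $\tau$ outside the exceptional set that has a $k$-dimensional $\rho$-gap subspace $W$ lies in $\Omega$, with $w=p_W$.

\emph{Step 2: $w$ is an eigenvector modulo most primes.} For $\ell\in\cL$, let $\Omega_\ell\subset\Omega$ be the set where $\max_m\|(w\tau_\ell)_m\|_\ell$ is attained by at least two weights. Put $a=\lambda(\ell)\in\bT(\Q_\ell)$ and $r=\lfloor\sqrt\rho/(4D^2)\rfloor$. Translation by $a$ changes $\hgt^\sharp$ by at most $D^2\log Q$. Hence those of $\tau,\tau a,\dots,\tau a^r$ that lie in $\Omega$ all have the same line $\Q w$. The convex function
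\[
j\mapsto\max_m\bigl(\log\|(w\tau_\ell)_m\|_\ell-mj\log\ell\bigr)
\]
has at most $2D^2$ break points, so at most $2D^2$ of these points lie in $\Omega_\ell$. By invariance,
\[
\mu_\bT(\Omega_\ell)\le2D^2/(r+1)\le8D^4\rho^{-1/2}.
\]
By Markov's inequality, outside a set of measure $32D^4D_1\rho^{-1/2}$ we have
\begin{equation}\label{few}
\sum_{\ell\in\cL:\ \tau\in\Omega_\ell}\log\ell\le\frac{\Theta}{4D_1}.
\end{equation}

\emph{Step 3: a larger gap.} Put $V_1=E\otimes E$. Its dimension and its weights are bounded by $D_1$. Give it the tensor norm $\|\cdot\|^\sharp$. Define $\|\cdot\|^*$ by changing this norm at each $\ell\in\cL$ to
\[
\|z\|_\ell^*=\max\Bigl(\max_m\|z_{m,m}\|^\sharp_\ell,\ \ell\max_{m\ne m'}\|z_{m,m'}\|^\sharp_\ell\Bigr),
\]
where $z_{m,m'}$ is the component in $E_m\otimes E_{m'}$. This norm does not depend on $\tau$.

Let $\tau\in\Omega$ satisfy \eqref{few}, and put $\alpha=2\hgt_\tau^\sharp(w)$. The two norms of $(w\otimes w)\tau_\ell$ agree when $\tau\notin\Omega_\ell$, and they always differ by a factor at most $\ell$. Thus $\hgt^*_\tau(w\otimes w)\le\alpha+\Theta/(4D_1)$. Put $\rho_1=\Theta/(4D_1^2)$. Lemma~\ref{gn}(d) gives a subspace $W_1\ni w\otimes w$ which is $V_1$ or a $\rho_1$-gap subspace for $\hgt^*_\tau$, and which satisfies
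\[
\hgt_\tau^*(W_1)\le\bigl(\alpha+\Theta/(2D_1)\bigr)\dim W_1.
\]
On the other hand, Lemma~\ref{gn}(a),(b) give $\hgt^\sharp_\tau(W_1)\ge(\alpha-2D_1^3)\dim W_1-2D_1^3$. Therefore
\[
\hgt^*_\tau(W_1)-\hgt_\tau^\sharp(W_1)\le\Theta/2+4D_1^4<\Theta.
\]
Each $\ell\in\cL$ contributes either $0$ or at least $\log\ell$ to the left side. So for some $\ell\in\cL$, the two norms agree on $(W_1\otimes\Q_\ell)\tau_\ell$.

Suppose that $W_1$ is $\lambda$-invariant but $w$ is not an eigenvector of $\lambda$. Let $m>m'$ be the two largest weights occurring in $y=w\tau_\ell$. The component of $y\otimes y$ of weight $m+m'$ is exactly $y_m\otimes y_{m'}+y_{m'}\otimes y_m$. It lies in $(W_1\otimes\Q_\ell)\tau_\ell$, and its two norms differ by the factor $\ell$. This is a contradiction. Hence, if $W$ is not $\lambda$-invariant, then $W_1$ is a $\rho_1$-gap subspace that is not $\lambda$-invariant.

\emph{Step 4: the induction.} The $X_j$ commute with all the weight projections used above. So their operator norms on $V_1$ are no larger than on $V$ at the finite places, and at most $2D$ times larger at infinity. Thus the new value of $\Delta$ is at most $\Delta+\log2D$. Meanwhile
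\[
\rho_1\ge e^{\delta\sqrt\rho/5}\ge\max(\rho+1+\log2D,\ 4^{20D_1}),
\]
so the induction hypothesis applies to $(V_1,\|\cdot\|^*,D_1,\rho_1)$. Summing over $k$, the measure in question is at most the quantity \eqref{err1} plus
\[
32D^5D_1\rho^{-1/2}+D\rho_1^{-1/4}.
\]
The first of these two terms is at most $32\rho^{-3/10}$. The second term and \eqref{err1} are exponentially small in $\sqrt\rho$. The total is at most $\rho^{-1/4}$.
\end{proof}

\subsection{The general case and non-escape of mass}
\begin{proof}[Proof of Theorem~\ref{nd}]
Choose $\ell\in\cP(\bH)\cap(x^{\delta/2},x]$, with $x$ large in terms of $D,\delta,x_0,\eps$. There are at most $D^2$ one-parameter unipotent subgroups $u(t)$ of $\bH(\Q_\ell)$ whose images generate the image of $\bH^u$ in $\GL(V)$. For each of them, apply Lemma~\ref{km} to the translate by $h$ and the map $t\mapsto h_\ell u(t)h_\ell^{-1}$ on $\ell^{-j}\Z_\ell$, and average over $h$. The set of $h$ having a $\rho$-gap subspace $W$ with
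\[
\|p_Wh_\ell\|_\ell<\sup_{t\in\ell^{-j}\Z_\ell}\|p_Wh_\ell u(t)\|_\ell
\]
has measure at most $2D^3/(\ell-1)$. These sets increase with $j$. Outside their union, the polynomial $p_Wh_\ell u(t)$ is bounded, hence constant. Since $\bH^u$ is normal, all $\rho$-gap subspaces are $\bH^u$-invariant outside a set of measure $\eps/2$.

Let $O\subset[\bH]$ be the open set where some $\rho$-gap subspace is invariant under $\bH^u$ but not under $\bH$. Write $\bH=\bM\ltimes\bR$, and let $\bZ$ be the connected centre of $\bM$. Then $\bZ$ is anisotropic and $\bH=\bZ\bH^u$. At most $D$ of the given cocharacters generate the image of $\bZ$. By Proposition~\ref{torus}, $(\mu_\bZ h)(O)\le D\rho^{-1/4}$ for every $h\in\bH(\A)$.

The measure $\mu_\bM$ is an average of translates of $\mu_\bZ$. The measure $\mu_\bH$ is the limit of the averages of $\mu_\bM r$ over $r$ in F{\o}lner sets of $\bR(\A)$. Indeed, $[\bH]\to[\bM]$ is proper, and any limit of these averages is $\bR(\A)$-invariant and projects to $\mu_\bM$. Since $O$ is open, $\mu_\bH(O)\le D\rho^{-1/4}$.
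\end{proof}

\begin{corollary}\label{tight}
Let $\varphi_i:\bH_i\to\bG$ be tame, and put $\mu_i=\varphi_{i*}\mu_{\bH_i}$.
\begin{enumerate}
\item[(a)] The sequence $\mu_i$ is tight.
\item[(b)] If $\bG$ is reductive and no $\varphi_i(\bH_i)$ lies in a proper parabolic $\Q$-subgroup, then $\mu_ig_i$ is tight for all $g_i\in\bG(\A)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Embed $\bG$ in $\SL_n$, and give $V=\Q^n$ the standard norm. As $\bG$ has no characters, $[\bG]\to[\SL_n]$ is proper. By Mahler's criterion, it suffices to bound the probability that $m_1<-n\rho$ for the translate by $g=\varphi_i(h)g_i$. In that event, Lemma~\ref{gn}(d) gives a subspace $W$ with $\hgt_g(W)<-n\rho$. It is a $\rho$-gap subspace, since $\hgt_g(V)=0$. By Theorem~\ref{nd}, it is enough to show that $W$ cannot be $\varphi_i(\bH_i)$-invariant when $\rho$ is large. For $g_i=e$ this follows from \eqref{invht}, since $\hgt(W)\ge0$.

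In case (b), let $P$ be one of finitely many homogeneous rational generators, of positive degree, of the $\bG$-invariant polynomials on $\bigwedge^{\dim W}V$. If $P(p_W)\ne0$, the product formula applied to $P(p_W)=P(p_Wg)$ gives $\hgt_g(W)\ge-O(1)$. So for large $\rho$ the vector $p_W$ is unstable. By Kempf's theorem \cite{Ke}, the stabilizer of a nonzero unstable rational vector lies in the parabolic subgroup of a nontrivial $\Q$-cocharacter. This subgroup is proper, because the connected centre of $\bG$ is anisotropic. Hence $\varphi_i(\bH_i)$ does not preserve $W$.
\end{proof}

\section{Diophantine measures and unipotent flows}\label{dioph}

In this section and the next, $\bG$ is connected and without characters.

Fix a normed representation $V$ of dimension $n$, a prime $p$ and $\xi\in\End(V\otimes\Q_p)$. For $L\in\mathbb N$, call $v\in V$ \emph{$L$-special} if it lies in a $\bG$-invariant subspace $W\subset V$ such that
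\[
\|w\xi\|_p\le p^{-L/2}\|w\|_p\qquad(w\in W\otimes\Q_p).
\]
Let $Z_L=Z_L(V,p,\xi)$ be the open set of points $\bG(\Q)g$ for which some $v$ that is not $L$-special satisfies
\begin{equation}\label{close}
\hgt_g(v)<\frac L{8n},\qquad\|vg_p\xi\|_p\le p^{-L}\|vg_p\|_p.
\end{equation}
A probability measure $\mu$ on $[\bG]$ is \emph{Diophantine} if $\mu(Z_L)\to0$ as $L\to\infty$, for all $V,p,\xi$. This property passes to absolutely continuous probability measures, and to images under the maps $[\bG]\to[\bG/\bN]$.

\begin{proposition}\label{limdioph}
For a tame generic sequence, every limit $\mu$ of $\mu_i$ is a Diophantine probability measure.
\end{proposition}
\begin{proof}
By Corollary~\ref{tight}, $\mu$ is a probability measure. Change the norm at $p$ to $\|w\|^*_p=\max(\|w\|_p,p^L\|w\xi\|_p)$. Let $g=\varphi_i(h)$, and let $v$ satisfy \eqref{close}. Then $\hgt^*_g(v)<L/(8n)$. By Lemma~\ref{gn}(d), $v$ lies in a subspace $W$ with $\hgt_g^*(W)\le L/4$ which is $V$ or an $L/(8n^2)$-gap subspace for $\hgt^*_g$. Given $\eps>0$, Theorem~\ref{nd} shows that, for $L\ge L_0(\eps)$ and $h$ outside a set of measure $\eps$, every such $W$ is $\varphi_i(\bH_i)$-invariant.

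In that case $\hgt(W)=\hgt_g(W)\le L/4$ by \eqref{invht}. So $W$ belongs to a finite set that depends only on $L$. By genericity, $W$ is $\bG$-invariant once $i\ge i_0(L)$. Moreover
\[
\hgt_g^*(W)-\hgt_g(W)\le L/4+O(1)\le\tfrac L2\log p
\]
for large $L$. Hence $\|\cdot\|_p^*\le p^{L/2}\|\cdot\|_p$ on $(W\otimes\Q_p)g_p=W\otimes\Q_p$, and $v$ is $L$-special. Thus $\mu_i(Z_L)\le\eps$ for $i\ge i_0(L)$. Since $Z_L$ is open, $\mu(Z_L)\le\eps$.
\end{proof}

\begin{lemma}\label{avoid}
Let $\mu$ be Diophantine, and let $A\subset V\otimes\Q_p$ be a subspace. For $\mu$-almost every $\bG(\Q)g$, each $v\in V$ with $vg_p\in A$ satisfies $v\bG(\Q_p)\subset A$.
\end{lemma}
\begin{proof}
Take $\xi$ with kernel $A$. If $v\bG(\Q_p)\not\subset A$, then $v$ is not $L$-special for large $L$. So a point at which the conclusion fails lies in $Z_L$ for all large $L$.
\end{proof}

For the rest of this section, assume that $\bG^u$ is simply connected. Let $p$ be a prime at which a Levi subgroup of $\bG$ is quasi-split; this excludes only finitely many primes. For a one-parameter unipotent subgroup $U\subset\bG(\Q_p)$ and $g\in\bG(\A)$, let $\bL_U(g)$ be the smallest $\Q$-subgroup whose $\Q_p$-points contain $g_pUg_p^{-1}$. It is connected and generated by unipotent elements. If it is normal, it equals $\bN_U$, the smallest normal $\Q$-subgroup containing $U$.

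We use the theorem of Ratner \cite{Ra} and Margulis--Tomanov \cite{MT}, in the form given by Tomanov \cite[Theorem 2]{To}. Let $S$ be a finite set of places containing $\infty$ and $p$, and let $\Gamma\subset\bG(\Q)$ be $S$-arithmetic. Then every $U$-ergodic probability measure on $\Gamma\backslash\bG(\Q_S)$ is the invariant measure on a closed orbit $\Gamma L'g$. Here $L'$ has finite index in $\bL(\Q_S)$ for some $\Q$-subgroup $\bL$, and $gUg^{-1}\subset L'$.

\begin{lemma}\label{ratner}
Let $\nu$ be a $U$-invariant probability measure on $[\bG]$. If $\bL_U(g)$ is normal for $\nu$-almost every $\bG(\Q)g$, then $\nu$ is $\bN_U(\A)$-invariant. The hypothesis holds if $\nu$ is Diophantine.
\end{lemma}
\begin{proof}
Put $\bN=\bN_U$ and $S=\{\infty,p\}$. For a compact open subgroup $K\subset\bG(\A^S)$, the space $[\bG]/K$ is a finite union of $S$-arithmetic quotients. For almost every ergodic component of the image of $\nu$, the hypothesis forces the group $\bL$ above to contain $\bN$. The group $\bN=\bN^u$ is simply connected with Levi subgroup quasi-split at $p$. So $\bN(\Q_p)$ is generated by one-parameter unipotent subgroups, and $\bN(\Q)\bN(\Q_p)$ is dense in $\bN(\A)$; see \cite[Chapter 7]{PR}. The first fact gives $\bN(\Q_p)\subset L'$. Letting $K$ shrink, we see that $\nu$ is $\bN(\Q_p)$-invariant.

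Lift $\nu$ to a Radon measure on $\bG(\A)$. For a closed normal unimodular subgroup, left and right invariance are equivalent, since both say that the conditional measures on cosets are Haar measures. The lift is therefore left invariant under $\bN(\Q)\bN(\Q_p)$, hence under $\bN(\A)$. So it is also right invariant under $\bN(\A)$.

For the last assertion, write $U=\exp(\Q_pY)$. Apply Lemma~\ref{avoid} to the subspaces $\{w:w\wedge Y=0\}$ of the exterior powers of $\Lie\bG$, and to the Pl\"ucker vector of $\Lie\bL_U(g)$. Almost surely, $\bL_U(g)$ contains every $\bG(\Q_p)$-conjugate of $U$. So does the intersection of the conjugates of $\bL_U(g)$. By minimality, $\bL_U(g)$ is normal.
\end{proof}

\begin{lemma}\label{lift}
Let $\bN=\bN^u$ be a connected normal subgroup of $\bG$, and let $\nu$ be an $\bN(\A)$-invariant probability measure on $[\bG]$. If the image of $\nu$ in $[\bG/\bN]$ is $(\bG/\bN)^u(\A)$-invariant, then $\nu$ is $\bG^u(\A)$-invariant.
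\end{lemma}
\begin{proof}
The group $\bN$ is simply connected. By the Hasse principle \cite[Theorem 6.6]{PR}, a rational point of $\bG/\bN$ that lifts to $\bG(\A)$ lifts to $\bG(\Q)$. So each nonempty fibre of $[\bG]\to[\bG/\bN]$ is a single $\bN(\A)$-orbit. An $\bN(\A)$-invariant probability measure is therefore determined by its image. Apply this to $\nu$ and $\nu u$, for $u\in\bG^u(\A)$.
\end{proof}

Note that $(\bG/\bN)^u$ is again simply connected.

\section{Measure rigidity}\label{rigid}

\begin{theorem}\label{classify}
Suppose that $\bG^u$ is simply connected, and let $\cP$ be a $(\delta,x_0)$-dense set of primes. For each $\ell\in\cP$, let $\lambda_{1,\ell},\dots,\lambda_{r,\ell}$ be commuting $\Q_\ell$-cocharacters of $\bG$ whose images do not all lie in one proper normal $\Q$-subgroup. Assume that their weights on a faithful representation are bounded independently of $\ell$. Let $S_\ell$ be the group generated by the $\lambda_{j,\ell}(\Q_\ell^\times)$. Then every Diophantine probability measure $\mu$ that is invariant under all the $S_\ell$ is $\bG^u(\A)$-invariant.
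\end{theorem}
\begin{proof}
We use induction on $\dim\bG$. There is nothing to prove if $\bG$ is a torus. Otherwise $\bG$ is not nilpotent, since in a nilpotent group all cocharacters lie in one normal torus. We discard finitely many primes from $\cP$ when convenient, decreasing $\delta$ if necessary.

\emph{Step 1: a quotient, and elements of controlled size.} There is a nontrivial quotient $\sigma:\bG\to\overline\bG\subset\SL_n$ with the following property:
\begin{equation}\label{centr}
\text{every normal $\Q$-subgroup of $\overline\bG$ containing a nontrivial torus has trivial centralizer.}
\end{equation}
If $\bG$ is not solvable, take an adjoint $\Q$-simple quotient. If $\bG$ is solvable, its maximal torus acts nontrivially on $\bR/[\bR,\bR]$. In that case take a quotient $\bT\ltimes\mathbf V$ in which a nontrivial torus $\bT$ acts faithfully and irreducibly on a vector group $\mathbf V$. A normal subgroup as in \eqref{centr} then contains $\mathbf V$ and a subtorus of $\bT$ with no nonzero fixed vector, which proves \eqref{centr}.

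Let $b$ bound the weights of all the $\sigma\lambda_{j,\ell}$. For every large $\ell\in\cP$, there is $a_\ell\in S_\ell$ with
\begin{equation}\label{size}
1<\|\sigma(a_\ell)\|_\ell\le\ell^{2b},\qquad\|\sigma(a_\ell)^{-1}\|_\ell\le\ell^{2bn}.
\end{equation}
To see this, choose $j$ such that $\sigma\lambda_{j,\ell}(t)=\sum_mt^m\pi_m$ is nontrivial. If all the $\pi_m$ are integral, take $t=\ell$; a negative weight occurs because the determinant is $1$. Otherwise the norm equals $1$ near $t=1$ and exceeds $1$ somewhere on $\Z_\ell^\times$. Lemma~\ref{poly}, applied to the smallest cell around $1$ on which the norm exceeds $1$ somewhere, gives a suitable $t$. The bound for the inverse follows from Cramer's rule.

\emph{Step 2: ergodic components.} Fix distinct $p,q\in\cP$, with $p$ as in \S\ref{dioph}. Let $B$ be the countable abelian group generated by the $a_\ell$, $\ell\ne p$, and the $\lambda_{j,q}(q)$. By the mean ergodic theorem, there is a F{\o}lner sequence $F_k\subset B$ such that, for almost every $x$, the measures $|F_k|^{-1}\sum_{c\in F_k}\delta_{xc}$ converge to the ergodic component $\nu_x$.

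From now on we work on the Borel set where this limit exists and is a probability measure, and we define $\nu_x$ as the limit. This set is invariant under the centralizer of $B$, which contains $\bG(\Q_p)$ and all the $S_\ell$. On it,
\begin{equation}\label{equiv}
\nu_{xc}=\nu_xc\quad\text{if $c$ centralizes $B$},\qquad\nu_{xc}=\nu_x\quad\text{if $c\in B$}.
\end{equation}

Choose $\lambda=\lambda_{j,p}$ with $\sigma\lambda$ nontrivial, and put $a=\lambda(p)$. Realize $\bG(\Q_p)$ as a group of matrices in which $\lambda$ is diagonal. Say that a matrix $Y$ has weight $m$ if $\lambda(t)Y\lambda(t)^{-1}=t^mY$. Then $Y\mapsto a^{-1}Ya$ multiplies the norm of such a matrix by $p^m$. Let $U^+$ be the unipotent group of those $g\in\bG(\Q_p)$ for which $g-1$ has only positive weights. Let $I_x$ be the stabilizer of $\nu_x$ in $U^+$. It is closed, and $I_{xa}=a^{-1}I_xa$.

\emph{Step 3: $I_x$ is almost surely nontrivial.} The set $X_0=\{x:I_x=\{1\}\}$ is invariant under $a$ and $B$. Suppose that it has positive measure. For this step, replace $\mu$ by its normalized restriction to $X_0$. Put
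\[
J(s)=\{g\in\bG(\Q_p):\|g-1\|_p\le p^{-s}\},\qquad I=[J(1):J(1)\cap aJ(1)a^{-1}].
\]
Let $V=\End(\Q^n)$, with the standard norm and the action $v\cdot g=\sigma(g)^{-1}v\sigma(g)$. Let $\xi$ be a nonzero multiple of the projection of $V\otimes\Q_p$ onto its positive weight spaces. We take the multiple so small that, for all $L\ge1$,
\begin{equation}\label{xi}
a^{-L}ga^L\in J(1)\quad\Longrightarrow\quad\|\sigma(g)\xi\|_p\le p^{-L}.
\end{equation}
Put $Z_L=Z_L(V,p,\xi)$. Fix $\beta>0$ with $2b(n+1)\beta<1/(8n^2)$. Then fix $\eps>0$, small in terms of $\beta,\delta$ and $I$.

By Lusin's theorem, there is a compact set $K\subset X_0$ with $\mu(K)>1-\eps$ on which $x\mapsto\nu_x$ is continuous. For $s\ge1$, the groups $J_k=J(s)\cap a^kJ(1)a^{-k}$, $k\ge0$, form a decreasing chain with $J_0=J(s)$ and $[J_k:J_{k+1}]\le I$. We claim that, for some $s$ and some neighbourhood $O$ of the identity in $\bG(\A^p)$, there are no $y$, $g=(g_p,g^p)$ and $k\ge0$ such that
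\begin{equation}\label{nobranch}
y,\,yg\in K,\qquad\nu_y=\nu_{yg},\qquad g^p\in O,\qquad g_p\in a^{-k}(J_k\setminus J_{k+1})a^k.
\end{equation}
Indeed, any such $g_p$ lies in the compact set $J(1)\setminus aJ(1)a^{-1}$. The components of $g_p-1$ of nonpositive weight have norm at most $p^{-s}$. If the claim failed, letting $s\to\infty$ and shrinking $O$ would produce $u\in U^+\setminus\{1\}$ and $y,yu\in K$ with $\nu_y=\nu_{yu}=\nu_yu$. This contradicts $K\subset X_0$. We may take $O$ relatively compact, with $\sigma(O)$ integral at all finite places.

Let $G_L$ be the set of $y\in K\setminus Z_L$ such that $ya^k\notin K$ for at most $4\eps L$ times $k\in[0,L)$. Call those times \emph{bad} for $y$. For large $L$, Markov's inequality and the Diophantine property give $\mu(G_L)\ge1/2$. By averaging, there is a point $x$ such that $y_\ell=xa_\ell\in G_L$ for at least half of the primes $\ell\in\cP\setminus\{p\}$ with $\ell\le e^{\beta L}$. These are at least $e^{\delta\beta L/2}$ primes. By \eqref{equiv}, the measure $\nu_{y_\ell a^k}$ does not depend on $\ell$.

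Cover $K$ by finitely many sets $y_0(J(s)\times O')$, where $O'^{-1}O'\subset O$. Sort our primes according to a member of this cover containing $y_\ell$, and according to the set of bad times of $y_\ell$. Within one class, write $y_\ell=y_0c_\ell$ with $c_\ell\in J(s)\times O'$. Consider the number of left cosets of $J_k$ met by the $p$-components of the $c_\ell$. It equals $1$ at $k=0$. At a bad time it is multiplied by at most $I$. At any other time it does not change, by the claim applied to the points $y_\ell a^k$.

Our primes therefore fall into at most
\[
O(1)\cdot I^{4\eps L}\sum_{j\le4\eps L}\binom Lj<e^{\delta\beta L/2}
\]
pairs consisting of a class and a coset of $J_L$. Hence there are $\ell\ne\ell'$ with $y_{\ell'}=y_\ell g$, where $g_p\in J_L$ and $g^p\in O$. Write $y_\ell=\bG(\Q)f$. Then some $\gamma\in\bG(\Q)$ satisfies
\[
f^{-1}\gamma f=g\,a_{\ell'}^{-1}a_\ell.
\]
Put $v=\sigma(\gamma)\in V$. By \eqref{size}, the $\ell$-component of $v\cdot f$ is not integral, so $v\ne1$. Also
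\[
\hgt_f(v)\le2b(n+1)\beta L+O(1)<L/(8n^2).
\]
At $p$ we have $v\cdot f_p=\sigma(g_p)$, which has norm at least $1$. By \eqref{xi}, $v$ satisfies \eqref{close} at the point $y_\ell$. Since $y_\ell\notin Z_L$, the vector $v$ is $L$-special.

Let $W\ni v$ be the corresponding $\bG$-invariant subspace. For large $L$, the space $W\otimes\Q_p$ has no positive weight, because $\xi$ acts on vectors of positive weight by a fixed nonzero scalar. The determinant of $\bG$ on $W$ is trivial, so $\lambda$ acts trivially on $W$. The kernel of $\overline\bG\to\GL(W)$ is thus a normal $\Q$-subgroup containing a nontrivial torus. It commutes with $v\ne1$, contrary to \eqref{centr}. Hence $X_0$ is null.

\emph{Step 4: invariance under a normal subgroup.} The function $F(x)=\sup_{u\in I_x}\|u-1\|_p$ is almost surely positive and satisfies $F(xa)\ge pF(x)$. By Poincar\'e recurrence, $F=\infty$ almost surely. Take $\exp Y_k\in I_x$ with $Y_k\to\infty$. Then $\exp(\Z_pY_k)\subset I_x$, so any limit of the lines $\Q_pY_k$ gives a nontrivial one-parameter unipotent subgroup $U_x\subset I_x$ (compare \cite[\S4]{SZ}).

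Apply Lemma~\ref{avoid} at the prime $q$ to each joint weight space of the $\lambda_{j,q}$ in each exterior power of $\Lie\bG$. The exceptional set is $\mu$-null, hence $\nu_x$-null for almost every $x$. Fix such an $x$, and let $w(g)$ be the Pl\"ucker vector of $\Lie\bL_{U_x}(g)$. The map $\bG(\Q)g\mapsto\Q_q\,w(g)g_q$ is well defined and $\bG(\Q_q)$-equivariant, and $\nu_x$ is invariant under the $\lambda_{j,q}(q)$. Under iteration of $\lambda_{j,q}(q)$, every line converges to a line of weight vectors. By Poincar\'e recurrence, $w(g)g_q$ lies in a joint weight space for $\nu_x$-almost every point.

By Lemma~\ref{avoid}, every $\lambda_{j,q}$ then acts by scalars on the $\bG$-span $W$ of $w(g)$. The kernel of $\bG\to\PGL(W)$ contains all these cocharacters, so it is $\bG$. Thus $\bL_{U_x}(g)$ is normal. By Lemma~\ref{ratner}, $\nu_x$ is $\bN(\A)$-invariant for some nontrivial connected normal subgroup $\bN=\bN^u$.

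There are countably many such $\bN$. For each of them, the set of $x$ for which $\nu_x$ is $\bN(\A)$-invariant is preserved by all the $S_\ell$, and in particular by $B$, because of \eqref{equiv}. Make these sets disjoint. This writes $\mu$ as a countable convex combination of Diophantine measures, each invariant under all the $S_\ell$ and under one $\bN(\A)$. The induction hypothesis for $\bG/\bN$ and Lemma~\ref{lift} show that each of them is $\bG^u(\A)$-invariant.
\end{proof}

\section{Proofs of Theorems~\ref{generic} and~\ref{main}}

\begin{proof}[Proof of Theorem~\ref{generic}]
Pass to a subsequence with $\mu_i\to\mu$. By Proposition~\ref{limdioph}, $\mu$ is a Diophantine probability measure.

\emph{Invariance when $\bG^u$ is simply connected.} We use induction on $\dim\bG$. We may assume that the sets $\cP(\bH_i)$ converge pointwise to a set $\cP$, which is again $(\delta,x_0)$-dense. Remove from $\cP$ the finitely many primes excluded in \S\ref{dioph}.

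Suppose first that $\mu$ is invariant under a nontrivial one-parameter unipotent subgroup $U\subset\bG(\Q_p)$ for some $p\in\cP$. By Lemma~\ref{ratner}, $\mu$ is $\bN_U(\A)$-invariant. The sequence $\bH_i\to\bG/\bN_U$ is tame and generic, so the induction hypothesis and Lemma~\ref{lift} apply.

Assume now that there is no such $U$. Then $\varphi_i(\bH_i^u)$ is trivial for large $i$. Otherwise $\mu_i$ would be invariant under $\exp(\Q_pY_i)$ with $Y_i$ nilpotent of norm $1$, and we could pass to a limit. So $\varphi_i(\bH_i)$ is a torus. It is generated by $r=\dim\bG$ cocharacters $\varphi_i\lambda$ as in (T2), repetitions being allowed.

Fix $\ell\in\cP$. For large $i$, these cocharacters are defined over $\Q_\ell$. Let $X_{j,i}\in\Lie\bG\otimes\Q_\ell$ be their derivatives. They are semisimple, with bounded integer eigenvalues. Suppose that $X_{j,i}\to\infty$ along a subsequence. Then we may assume that $c_iX_{j,i}\to Y\ne0$ for scalars $c_i\to0$, and $Y$ is nilpotent. For $t\in\Q_\ell$ and large $i$, the element $\exp(tc_iX_{j,i})$ is defined and preserves $\mu_i$. These elements converge to $\exp(tY)$, contrary to our assumption.

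So the $X_{j,i}$ are bounded, and by a diagonal argument we may assume that they converge for all $j$ and $\ell$. The weight projections are fixed polynomials in $X_{j,i}$. Hence the cocharacters converge to commuting $\Q_\ell$-cocharacters $\lambda_{j,\ell}$ with bounded weights, and $\mu$ is invariant under $\lambda_{j,\ell}(\Q_\ell^\times)$. Suppose that, for some $\ell$, all the $\lambda_{j,\ell}$ lie in a normal subgroup $\bN$. On a faithful representation of $\bG/\bN$, the bounded integer eigenvalues of $X_{j,i}$ then tend to $0$, so they vanish for large $i$. By genericity, $\bN=\bG$. Theorem~\ref{classify} now shows that $\mu$ is $\bG^u(\A)$-invariant.

\emph{Invariance in general.} Let $\widetilde\bH_i$ be the identity component of $\bH_i\times_\bG\widetilde\bG$. The projection $\iota:\widetilde\bH_i\to\bH_i$ is a central isogeny of bounded degree. The image of $\widetilde\bH_i(\A)$ is normal in $\bH_i(\A)$, so
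\[
\mu_i=\int_{[\bH_i]}\nu_{i,c}\,d\mu_{\bH_i}(c),\qquad\nu_{i,c}=\bigl((\varphi_i\iota)_*\mu_{\widetilde\bH_i}\bigr)\varphi_i(c).
\]
Suppose that $\mu(F)\ne0$ for a function $F(x)=f(xu)-f(x)$, with $f\in C_c([\bG])$ and $u\in\bG(\A)^+$. By tightness, along a subsequence we can choose $c_i\in\bH_i(\A)$ such that $|\nu_{i,c_i}(F)|$ is bounded below and
\[
\varphi_i(c_i)=\gamma_ik_i,\qquad\gamma_i\in\bG(\Q),\quad k_i\to k.
\]
Then $\nu_{i,c_i}=(\psi_{i*}\mu_{\widetilde\bH_i})k_i$, where $\psi_i=\gamma_i^{-1}(\varphi_i\iota)\gamma_i$.

The sequence $\psi_i$ is generic. Otherwise, by Chevalley's theorem, some line $W$ in a representation of $\bG$ is preserved by infinitely many of the images but not by $\bG$. The line $W_i=W\gamma_i^{-1}$ is then $\varphi_i(\bH_i)$-invariant, and by \eqref{invht}
\[
\hgt(W_i)=\hgt_{\varphi_i(c_i)}(W_i)=\hgt_{k_i}(W)=O(1).
\]
So $W_i$ is constant along a subsequence, which contradicts the genericity of $\varphi_i$.

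The $\psi_i$ lift to a tame generic sequence in $\widetilde\bG$. By the previous case, and since $\bG(\A)^+$ is normal, every limit of $\nu_{i,c_i}$ is $\bG(\A)^+$-invariant. This contradicts the choice of $c_i$. Hence $\mu$ is $\bG(\A)^+$-invariant.

\emph{Homogeneity.} The subgroup $\bG(\Q)\bG(\A)^+$ is closed and contains the commutators of $\bG(\A)$. The quotient $C$ by it is a compact abelian group, and a $\bG(\A)^+$-invariant probability measure on $[\bG]$ is determined by its image in $C$. The image of $\mu_i$ is the Haar measure of a closed subgroup, so its Fourier transform is the indicator function of a subgroup of $\widehat C$. A pointwise limit of such functions has the same form. Thus $\mu=\mu_M$, where $M$ is the preimage of a closed subgroup of $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $\mu_\bH g_i$ does not tend to $0$. Along a subsequence, the supports meet a fixed compact set. So we may write $h_ig_i=\gamma_ik_i$, with $h_i\in\bH(\A)$, $\gamma_i\in\bG(\Q)$ and $k_i\to k$. Then
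\[
\mu_\bH g_i=(\varphi_{i*}\mu_\bH)k_i,\qquad\varphi_i(h)=\gamma_i^{-1}h\gamma_i.
\]
Let $\bL$ be a connected subgroup of least dimension that contains infinitely many of the images, and keep only those indices. By minimality, $\bL$ has no characters and $\varphi_i:\bH\to\bL$ is generic. The sequence is tame, so Theorem~\ref{generic} gives (2). The criterion excluding (1) is Corollary~\ref{tight}(b). It applies to $\mu_H$ as well, since $\mu_H$ is bounded by a multiple of $\mu_\bH$.

For a nonzero limit of $\mu_Hg_i$, argue in the same way, with $h_i\in H$ and with the maps
\[
\widehat\varphi_i(h)=(\gamma_i^{-1}h\gamma_i,\ h)\in\bG\times\bH.
\]
We obtain $\widehat\varphi_{i*}\mu_\bH\to\mu_{\widehat M}$ on $[\widehat\bL]$, for a subgroup $\widehat\bL\subset\bG\times\bH$. The preimage $O\subset[\widehat\bL]$ of the orbit of $H$ is open and closed, so the normalized restrictions to $O$ converge too. The map $\widehat\bL(\Q)\to\bH(\Q)$ is onto, and $\widehat\bL(\Q)\subset\widehat M$. Therefore $O$ meets the support of $\mu_{\widehat M}$ in a single orbit of $\widehat M\cap(\bG(\A)\times H)$. Projecting to $[\bG]$ and translating by $k$, we see that the limit of $\mu_Hg_i$ is a homogeneous probability measure.
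\end{proof}

\section{Proofs of Corollary~\ref{maxrank} and Theorem~\ref{packets}}

\begin{proof}[Proof of Corollary~\ref{maxrank}]
If $\bH$ lay in a proper parabolic $\Q$-subgroup, it would lie in a Levi subgroup of it, and so would centralize a nontrivial $\Q$-split torus. As $\bH$ contains a maximal torus, this split torus would be central in $\bH$, and $\bH$ would have a character. So alternative (2) of Theorem~\ref{main} holds along a subsequence of any given subsequence.

A connected subgroup containing a given maximal torus is determined by its roots, and it has finite index in its normalizer. We may therefore assume that $\bL'=\gamma_i\bL\gamma_i^{-1}$ is constant, and then that the $\gamma_i$ lie in a single coset $\bL'(\Q)\gamma$. Hence $g_i$ is bounded in $\bL'(\A)\backslash\bG(\A)$. Under the divergence hypothesis, this forces $\bL=\bG$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{packets}]
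Let $\bT_i\subset\PGL_d$ be the torus attached to $\mathfrak a_i$, and put $g_i=g_{\mathfrak a_i}s_i\in\PGL_d(\R)$. The inclusions of the $\bT_i$ form a tame sequence, because all maximal tori are conjugate over $\overline\Q$. Each $\bT_i$ acts irreducibly over $\Q$, so it lies in no proper parabolic $\Q$-subgroup. By Corollary~\ref{tight}(b), any subsequence has a further subsequence along which $t_ig_i=\gamma_ik_i$, with $t_i\in\bT_i(\A)$, $\gamma_i\in\PGL_d(\Q)$ and $k_i\to k$.

Suppose that a proper connected subgroup $\bL$ contains infinitely many of the tori $\gamma_i^{-1}\bT_i\gamma_i$. The roots of $\bL$ define a Galois-invariant preorder on the $d$ embeddings of $K_i$. The Galois group acts transitively on them, so this preorder is an equivalence relation. It has more than one class, since $\bL$ is proper. Hence there is a fixed nonscalar rational matrix $z$, commuting with $\bL$, such that $z_i=\gamma_iz\gamma_i^{-1}$ lies in $K_i\subset\End(\Q^d)$.

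At the finite places $g_i$ is trivial, so there $z_i=t_i^{-1}z_it_i=k_i^{-1}zk_i$. The $z_i$ therefore have bounded denominators, and $Nz_i\in\mathcal O_i$ for a fixed integer $N\ge1$. These numbers are irrational and have the same minimal polynomial. This contradicts the hypothesis.

Thus the sequence $\gamma_i^{-1}\bT_i\gamma_i$ is generic. By Theorem~\ref{generic}, every limit of $\mu_{\bT_i}g_i$ is a probability measure invariant under the image of $\SL_d(\A)$. Its projection to $X$ is $\SL_d(\R)$-invariant, and so it is the Haar measure.
\end{proof}

\end{document}
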